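# 99% Revenue from Many Constrained Buyers in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller offers $m$ items to $n$ unit-demand buyers, or more generally to additive buyers under a downward-closed feasibility constraint. All $nm$ values are independent. Two kinds of algorithms are known for this problem:

- *Approximation:* under per-buyer demand constraints, polynomial-time algorithms secure a small constant fraction of the optimal revenue.
- *Reduction to welfare:* a $1-\varepsilon$ fraction can be secured in time polynomial in the number of buyer types, which is exponential in $m$.

We obtain a $1-\varepsilon$ fraction in quasi-polynomial time, for arbitrary finitely supported distributions and any downward-closed constraint with a welfare-maximization oracle. The mechanism is exactly Bayesian incentive compatible. This answers a question of Kothari, Mohan, Schvartzman, Singla and Weinberg (FOCS 2019), who asked for a subexponential-time scheme for multiple unit-demand buyers. They also asked about subadditive buyers. There we show that exponentially many value or demand queries are needed, even with one buyer.

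## 1 Introduction

Selling $m$ items to $n$ unit-demand buyers with independent values is one of the basic problems of algorithmic mechanism design [CHK07, CHMS10]. An instance is a list of $nm$ one-dimensional distributions, yet each buyer has exponentially many types. Exact revenue maximization is intractable already for one buyer [DDT14, CDO+15, LLW26], so the natural goal is a $1-\varepsilon$ fraction of the optimum.

One line of work designs simple mechanisms [CHMS10, BILW14, CDW16, CZ17]. They can be computed in polynomial time for a wide range of valuations [COZ22], but their guarantees forfeit most of the revenue.

A second line reduces revenue maximization to welfare maximization [CDW12]. This reduction loses almost nothing and allows arbitrary feasibility constraints. However, it has variables for every type of every buyer, so with independent items it takes exponential time.

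Kothari et al. [KMS+19] broke the exponential barrier for a *single* unit-demand buyer. Their Open Question 2 asks for a subexponential-time approximation scheme for *multiple* unit-demand, additive or subadditive buyers. Their Open Question 1 includes the same question for one subadditive buyer. Can the seller come close to the optimum without enumerating types?

### 1.1 Our Contribution

**In short (informal):** *With independent values, a seller who can maximize welfare can also obtain 99% of the optimal revenue, with quasi-polynomial overhead.*

Let $N$ be the sum of the support sizes of the $nm$ value distributions.

**Theorem 1.1.** *There is a randomized algorithm that receives $\varepsilon\in(0,1/2)$, the distributions, and a welfare oracle for a downward-closed feasibility constraint, and runs in expected time*
$$\exp\big((\varepsilon^{-1}\log N)^{O(1/\varepsilon^2)}\big)\cdot\mathrm{poly}(\text{input length}).$$
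*With probability at least $1-2^{-N}$, it outputs a feasible, Bayesian incentive compatible and Bayesian individually rational mechanism that earns at least a $1-\varepsilon$ fraction of the optimal revenue and runs within the same expected time.*

Neither buyers nor items need be identically distributed. We assume no regularity and no bound on the range of the values. In the standard settings the oracle is a matching or matroid intersection algorithm.

**Corollary 1.2.** *Revenue maximization has a quasi-polynomial-time approximation scheme for any number of buyers with independent item values, each of whom is unit-demand, $k$-demand, or additive subject to her own matroid.*

For general subadditive valuations the answer is negative.

**Theorem 1.3.** *For every constant $\varepsilon>0$, obtaining a $6/7+\varepsilon$ fraction of the optimal revenue from one buyer who is subadditive over $m$ independent items requires $2^{\Omega(m)}$ value or demand queries.*

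We do not determine whether polynomial time is possible in Theorem 1.1.

### 1.2 Relation to work on near-optimal revenue

Our starting point is the analysis of Feldman, Friedler and Rubinstein [FFR18], who reach 99% of the optimal revenue by recruiting additional buyers. They tune the cutoffs of the core-tail decomposition [LY13, BILW14] so that it loses only an $\varepsilon$ fraction. Rare high values then separate across items and buyers, a few outlying items are treated jointly, and the rest concentrate. Their additional buyers make it likely that someone has the desired values on all the outliers. We use the same division for a computational question, and pay for unlikely configurations of outliers with running time.

The closest algorithmic result is the single-buyer scheme of [KMS+19]. Jin and Lu [JL26] still list it as the only progress of its kind for a unit-demand buyer. The published schemes for many buyers that avoid enumerating types need symmetry [DW12], or additive buyers with monotone hazard rates [CH13]. Hardness for a combinatorial buyer was known without item independence [CDW13, CW20].

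We borrow several other tools.

- Charging for very high values according to the largest allocation probability in the core follows [BGN17, KMS+19].
- Discounting prices to absorb incentive errors is the standard nudge argument (see [CHK07]).
- Approximating a smoothed function by a low-degree polynomial comes from learning theory [KOS04].
- We sample type profiles as in [CDW12], and hide a buyer among samples as in [HKM11].
- Bernoulli factories were brought to mechanism design in [DHKN17] and applied to interim rules in [BMMP24].

The main new step is Theorem 7.1: it suffices to impose incentive constraints between a type and a random perturbation of it.

## 2 Model

Buyer $i$ has value $v_{ij}\ge0$ for item $j$, drawn independently from a distribution $D_{ij}$ that is given as a finite list of rationals. Let $D=\times_{ij}D_{ij}$ and $N=\sum_{ij}|\mathrm{supp}\,D_{ij}|\ge nm$. We assume $N\ge2$.

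The seller chooses a set of buyer-item pairs from a downward-closed family $\mathcal F$. A buyer's utility is the sum of her values for the items she receives, minus her payment. We assume that $\mathcal F$ contains all singletons, since a pair that can never be allocated may be deleted.

Let $P$ be the convex hull of the indicator vectors of $\mathcal F$, and let $P_i\subseteq[0,1]^m$ be its projection to buyer $i$. The *welfare oracle* receives weights $\psi$ and returns a set attaining $W(\psi)=\max_{a\in P}\psi\cdot a$.

The *interim rule* $(x_i(v_i),p_i(v_i))$ of a mechanism gives buyer $i$'s expected allocation and payment when she reports $v_i$ and the others are truthful. Write $u_i(v_i)=v_i\cdot x_i(v_i)-p_i(v_i)$. The mechanism is *truthful* if it is Bayesian individually rational and Bayesian incentive compatible, that is,
$$u_i(v)\ge0\quad\text{and}\quad u_i(v)\ge u_i(s)+(v-s)\cdot x_i(s)\qquad\text{for all } i \text{ and all types } v,s.$$
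Let $\mathrm{Rev}$ be the largest expected revenue of a truthful mechanism.

This model includes buyers who value a bundle by its best subset in a private downward-closed family. Indeed, handing such a buyer only the subset that is best under her report preserves her truthful utility and does not help a lie. For matroids, $\mathcal F$ is the intersection of the direct sum of the buyers' matroids with the partition matroid of the items. Hence Corollary 1.2 follows from Theorem 1.1.

## 3 Overview of Proofs

**Tail.** We choose a cutoff so high that it is rarely exceeded by anyone. A buyer whose value for an item is far above the cutoff can then be sold that item separately. The core affects this sale through a single number: the largest probability with which a core type receives the item (Section 5).

**Core.** Suppose that the optimal mechanism redraws each reported value with a small probability. It remains truthful, loses little revenue, and is now very close to a polynomial of polylogarithmic degree. We optimize over such polynomials, checking incentives only between a random type and a noisy copy of it (Section 6). The solution need not be truthful.

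**Theorem 7.1 (single buyer).** To repair incentives, we group types by the few items that contribute most to their value. Each group becomes one offer, which lets the buyer choose any point of a polytope for a fixed price. The value of the remaining items concentrates, except that the buyer may want a few of them very much. We therefore require the polytope to resemble the group's original allocations on every small set of items. We lose only the items of intermediate rank, and a pigeonhole argument makes their contribution small.

**Theorem 8.1 (many buyers).** We repair the buyers one at a time, and represent the needs of the others by a convex production cost. The resulting promises are almost feasible. After scaling by $1-\varepsilon$ they can be delivered exactly.

Section 9 combines these steps, and Section 10 proves Theorem 1.3.

## 4 Preliminaries

We prove a guarantee of $1-O(\varepsilon)$, with $1/\varepsilon$ an integer that is at least $100$. Unless all values are zero, we can scale them so that $\max_{i,j,t}\,t\Pr[v_{ij}\ge t]=1$. Then $\mathrm{Rev}\ge1$.

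By [GLS88], the oracle lets us solve linear programs over $P$ exactly, and write a point of $P$ as a lottery over $\mathcal F$, in polynomial time. Each sampling step in the construction of the mechanism can be made to fail with probability $\zeta$ at a cost polynomial in $\log(1/\zeta)$. We take a union bound and assume that all these steps succeed. Running times omit factors polynomial in the input length.

**Cutoff setting.** Let $B=(N/\varepsilon)^6$. The cutoff $H$ is one of $B,B^2,\dots,B^{1/\varepsilon}$. Put
$$M=NH,\qquad L=\lceil\ln M\rceil,\qquad \theta=\varepsilon^2/L.$$
The *core distribution* $C=\times_iC_i$ is $D$ conditioned on all values being at most $H$. Note that $\Pr[v_{ij}>H]\le1/H$.

Let $\rho_{ij}=\max_{t\ge BH}t\Pr[v_{ij}\ge t]\le1$, attained at $t_{ij}$. For *caps* $w\in[0,1]^{n\times m}$, define
$$\mathrm{Tail}(w)=\sum_{ij}(1-w_{ij})\rho_{ij},\qquad Q_i(w)=\{x\in P_i:x\le w_i\}.$$

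### 4.1 Lemmas for noise and coins

A *noisy pair* $(s,v)$ for a product distribution is generated as follows. Draw $s$, put each coordinate in a set $U$ independently with probability $\theta$, and obtain $v$ from $s$ by redrawing the coordinates in $U$.

**Lemma 4.1** (Reverse hypercontractivity [MOS13]). *In any finite product space, if $A$ and $A'$ have probability at least $\alpha$, then $\Pr[s\in A,\ v\in A']\ge\alpha^{2/(1-\sqrt{1-\theta})}\ge\alpha^{4/\theta}$.*

**Lemma 4.2.** *Let $A,A'$ have probability at least $\alpha$, where $\alpha\le1/4$, and let $\lambda=(5/\theta)\ln(1/\alpha)$. Attach a vector $z(s)\ge0$ to each $s\in A$. Let $\mathcal E$ be a set of pairs that contains the noisy pair with probability at most $e^{-\lambda}$. Then some $(s,v)\in(A\times A')\setminus\mathcal E$ satisfies*
$$\sum_{j:\,v_j\ne s_j}z_j(s)\le2\theta\|z(s)\|_1+\lambda\|z(s)\|_\infty .$$

*Proof.* Fix $s$ with $z=z(s)\neq0$. Since $e^y\le1+2y$ on $[0,1]$,
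$$\mathbb E\exp\Big(\sum_{j\in U}z_j/\|z\|_\infty\Big)\le\exp\big(2\theta\|z\|_1/\|z\|_\infty\big).$$
By Markov's inequality, the claimed bound fails with probability at most $e^{-\lambda}$. As $2e^{-\lambda}=2\alpha^{5/\theta}<\alpha^{4/\theta}$, Lemma 4.1 leaves a suitable pair. ∎

**Lemma 4.3.** *Let $x\ge0$ and $\xi>0$ be known. Given a coin of unknown bias $z\ge x+\xi$, one can generate a coin of bias exactly $x/z$ with $O(\xi^{-2})$ flips in expectation.*

*Proof.* Huber [Hub16] turns a coin of bias $y\le(1-\xi)/2$ into one of bias $2y$ with $O(1/\xi)$ expected flips. Apply this to $y=(1-z+x)/2$ and complement the result, which gives bias $z-x$. Now repeatedly flip either an $x$-coin or a $(z-x)$-coin, chosen uniformly, until one shows heads. This is the $x$-coin with probability $x/z$, and it takes $2/z$ rounds in expectation. ∎

### 4.2 Menus, costs and deficits

Fix caps $w$. A *menu* for buyer $i$ is a list of offers. Each offer is a polytope $K\subseteq Q_i(w)$, over which we can optimize linear functions, together with a nonnegative price. The null offer $(\{0\},0)$ is always present.

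The buyer picks an offer and a point $X\in K$ that maximize her utility, with ties broken by a fixed rule. We call $X$ her *promise*. We write $\mathrm{Pay}$ for her expected payment under $C_i$. A *random menu* is a lottery over menus that is independent of the type.

A *cost* is a convex, nondecreasing, piecewise linear function $\Phi$ on $[0,1]^m$ with $\Phi(0)=0$, whose epigraph is a rational polyhedron with a $\mathrm{poly}(M)$-time separation oracle.

Let $X_1,\dots,X_n\in[0,1]^m$ be independent, with finitely supported laws $\mu=(\mu_1,\dots,\mu_n)$. The *shortfall* of an allocation rule $a(X)\in P$ is
$$\sum_i\mathbb E\,\big\|(X_i-\mathbb E[a_i\mid X_i])^+\big\|_1 .$$
The *deficit* $\mathrm{Def}(\mu)$ is the least possible shortfall.

By Jensen's inequality, the deficit is unchanged if we allow randomized rules. It is also unchanged if each $X_i$ is a function of an independent signal $Z_i$, the rule sees $Z$, and we condition on $Z_i$. The minimax theorem therefore gives
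$$\mathrm{Def}(\mu)=\max_{\psi_i(\cdot)\in[0,1]^m}\ \sum_i\mathbb E[\psi_i(Z_i)\cdot X_i]-\mathbb E\,W(\psi_1(Z_1),\dots,\psi_n(Z_n)).\tag{1}$$

## 5 Tail: Bounded Values with Capped Allocations

**Theorem 5.1** (Core-tail decomposition). *For some cutoff $H$ there are caps $w$ and a truthful mechanism for $C$, with interim allocations $x_i\le w_i$ and interim payments $p_i\ge0$, whose revenue is at least $(1-3\varepsilon)\mathrm{Rev}-\mathrm{Tail}(w)$.*

**Proof outline.** Types with two values above $H$ pay little. For a suitable $H$, so do types whose largest value lies between $H$ and $BH$. The remaining non-core types are covered by $\mathrm{Tail}(w)$.

Fix an optimal mechanism for $D$. We may assume $p_i\ge0$. Otherwise we raise all of buyer $i$'s payments until the least is zero, which keeps individual rationality because any type can imitate the one that pays zero. Let $w_{ij}$ be the maximum of $x_{ij}$ over core types.

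### 5.1 One value in the tail

**Lemma 5.2.** *Fix $i,j$ and values $v_{i,-j}$ that are all at most $H$. Then $\mathbb E_{v_{ij}}\big[p_i(v_i)\,\mathbb I[v_{ij}\ge BH]\big]\le(1-w_{ij})\rho_{ij}+2m/B$.*

*Proof.* For $t\geq0$, let $f(t)$ be the best utility that a buyer with values $(t,v_{i,-j})$ gets from any report. This function is convex with slopes in $[0,1]$. Let $f'$ be its right derivative and put $\sigma=f'(BH)$.

We have $f(0)\le mH$. Core types pay at most $mH$, so $f(t)\ge w_{ij}t-mH$. By convexity, $\sigma\ge w_{ij}-2m/B$. For $t\ge BH$ in the support, $x_{ij}$ is a subgradient of $f$ at $t$, and hence
$$p_i\le tf'(t)-f(t)+mH\le BH\Big(\sigma-w_{ij}+\frac{2m}B\Big)+\int_{(BH,t]}\tau\,df'(\tau).$$
Take expectations, using $\tau\Pr[v_{ij}\ge\tau]\le\rho_{ij}$ for $\tau\ge BH$. The result is at most $\rho_{ij}(\sigma-w_{ij}+2m/B)+\rho_{ij}(1-\sigma)$. ∎

### 5.2 Proof of Theorem 5.1

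The intervals $(H,BH)$ are disjoint for the $1/\varepsilon$ cutoffs. Choose $H$ so that types whose largest value lies in $(H,BH)$ pay at most $\varepsilon\mathrm{Rev}$ in total.

For one additive buyer with independent items, the optimal revenue is at most $m$ times the revenue of selling separately (see [BILW14]). Apply this to buyer $i$'s interim rule, conditioned on the events $v_{ij}>H$ and $v_{ij'}>H$, whose probabilities are $q,q'\le1/H$. These types contribute at most
$$qq'\cdot m\,(1/q+1/q'+m)\le3m/H.$$
The sum over $i$ and $j<j'$ is at most $\varepsilon$. By Lemma 5.2, the remaining non-core types contribute at most $\mathrm{Tail}(w)+\varepsilon$. So core types contribute at least $(1-3\varepsilon)\mathrm{Rev}-\mathrm{Tail}(w)$.

It remains to collect this amount under $C$. Let $q_i$ be the probability that buyer $i$ is not in the core. Independently with probability $q_i$, replace her by a sampled non-core type, and give and charge her nothing. Run the optimal mechanism on the resulting profile. Her interim rule is $(1-q_i)(x_i,p_i)$, as required. ∎

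## 6 Core: A Low-Degree Relaxation with Local Incentives

**Theorem 6.1.** *Given $H$ and $0<\gamma\le M^{-6}$, in time $N^{O(\log(1/\gamma)/\theta)}$ we can compute caps $w$ and functions $x_i:\mathrm{supp}\,C_i\to Q_i(w)$ and $u_i:\mathrm{supp}\,C_i\to[0,M]$, which can be evaluated in the same time, such that:*

*(a) For a noisy pair from $C_i$, $\ \Pr[u_i(v)<u_i(s)+(v-s)\cdot x_i(s)-1/M]\le\gamma$.*

*(b) The laws of $x_1(v_1),\dots,x_n(v_n)$ have deficit at most $M^{-6}$.*

*(c) If $H$ is the cutoff of Theorem 5.1, then $\sum_i\mathbb E[v_i\cdot x_i(v_i)-u_i(v_i)]+\mathrm{Tail}(w)\ge(1-4\varepsilon)\mathrm{Rev}$.*

**Proof outline.** Noise costs a $\theta$ fraction of the welfare, and in the core the welfare is $O(L)\cdot\mathrm{Rev}$. The noisy mechanism is close to a polynomial, so we can search for it with a convex program.

### 6.1 Adding noise

**Lemma 6.2.** $\mathbb E_{v\sim C}W(v)\le4L\cdot\mathrm{Rev}$.

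*Proof.* Let $S(v,t)\in\mathcal F$ maximize $\sum_{(i,j)\in S}(v_{ij}-t)$. Running VCG on these reduced values and charging an additional $t$ per pair is truthful. Hence $\mathbb E_D|S(v,t)|\le\min\{N,\mathrm{Rev}/t\}$.

For a core profile, the maximum is a convex function of $t$ with slope $-|S(v,t)|$, and it vanishes at $t=H$. So $W(v)=\int_0^H|S(v,t)|\,dt$. The core has probability at least $1/2$, which gives $\mathbb E_CW\le2(1+\mathrm{Rev}\cdot\ln(NH))$. ∎

Let $a^*(v)\in P$, $x_i^*$ and $u_i^*\in[0,M]$ describe the mechanism of Theorem 5.1. Obtain $v'$ from $v$ by redrawing a $\theta$-random set $U$ of pairs, and define
$$a^\circ_{ij}(v)=\mathbb E\big[a^*_{ij}(v')\,\mathbb I[(i,j)\notin U]\big],\qquad u_i^\circ(v_i)=\mathbb E\,u^*_i(v'_i).$$

**Lemma 6.3.** *These functions describe a truthful mechanism for $C$ that respects the same caps and loses at most $4\varepsilon^2\mathrm{Rev}$ in revenue. For every $d$, each $a^\circ_{ij}$ and $u^\circ_i/M$ is within $(1-\theta)^d$ in $L^2(C)$ of a sum $\sum_{|S|\le d}f_S(v_S)$ with $|f_S|\le2^d$.*

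*Proof.* We have $a^\circ(v)\in P$ by convexity and downward closure. The interim allocation is $x^\circ_{ij}(v_i)=\mathbb E[x^*_{ij}(v_i')\,\mathbb I[(i,j)\notin U]]\le w_{ij}$. Apply the same $U$ and the same fresh values to two types $v,s$ of buyer $i$. Then
$$u_i^\circ(v)-u_i^\circ(s)\ge\mathbb E[(v'-s')\cdot x_i^*(s')]=(v-s)\cdot x_i^\circ(s).$$
Expected utilities are unchanged and welfare is multiplied by $1-\theta$, so Lemma 6.2 bounds the loss.

In the orthogonal (Efron-Stein) decomposition of a $[0,1]$-valued function, the component of $S$ depends only on $v_S$ and is bounded by $2^{|S|}$. The noise multiplies it by a factor of at most $(1-\theta)^{|S|}$. Now drop the components with $|S|>d$. ∎

### 6.2 Proof of Theorem 6.1

The variables are $w$ and the tables of functions $\tilde a_{ij}(v)$ and $\tilde u_i(v_i)$ of the form $\sum_{|S|\le d}f_S(v_S)$, with $|f_S|\le2^dM$. There are $N^{O(d)}$ variables. The function $\tilde x_i(v_i)=\mathbb E_{v_{-i}}\tilde a_i(v)$ is explicit and linear in them. With distances in $\ell_1$ and $(s_i,v_i)$ a noisy pair, let
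$$\begin{aligned}\mathrm{Viol}=\mathbb E\,\mathrm{dist}(\tilde a(v),P)+\sum_i\mathbb E\Big[&\|(\tilde x_i(v_i)-w_i)^+\|_1+\mathrm{dist}(\tilde u_i(v_i),[0,M])\\&+\big(\tilde u_i(s_i)+(v_i-s_i)\cdot\tilde x_i(s_i)-\tilde u_i(v_i)\big)^+\Big].\end{aligned}$$
We maximize, to within $1/M$, the concave function
$$G=\sum_i\mathbb E[v_i\cdot\tilde x_i(v_i)-\tilde u_i(v_i)]+\mathrm{Tail}(w)-(M^4/\gamma)\,\mathrm{Viol}.$$
The integrand is bounded and Lipschitz, with constants $\mathrm{poly}(N^d,1/\gamma)$. By Hoeffding's inequality and a net, a sample of size $\mathrm{poly}(N^d,1/\gamma)$ approximates $G$ uniformly. The sampled problem is a linear program over copies of $P$.

The polynomials of Lemma 6.3 have $\mathrm{Viol}=O(M^2)(1-\theta)^d$, and truncation changes the revenue term by no more than this order. So for a suitable $d=O(\log(1/\gamma)/\theta)$ and the cutoff of Theorem 5.1, our solution has $G\ge(1-3\varepsilon-4\varepsilon^2)\mathrm{Rev}-2/M$.

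For every cutoff, comparison with the zero solution gives $G\ge-1$. The first two terms of $G$ total at most $2M+M\cdot\mathrm{Viol}$. Therefore $\mathrm{Viol}\le6\gamma/M^3$.

Let $x_i(v_i)$, $u_i(v_i)$ and $a(v)$ be nearest points to $\tilde x_i(v_i)$, $\tilde u_i(v_i)$ and $\tilde a(v)$ in $Q_i(w)$, $[0,M]$ and $P$, respectively. Let $y_i(v_i)\in P_i$ be the interim allocation of $a$. The coordinatewise minimum of $y_i$ and $w_i$ lies in $Q_i(w)$, so
$$\|x_i-\tilde x_i\|_1\le\|y_i-\tilde x_i\|_1+\|(\tilde x_i-w_i)^+\|_1 .$$
It follows that $\sum_i\mathbb E\|x_i-\tilde x_i\|_1\le\mathrm{Viol}$ and $\sum_i\mathbb E\|x_i-y_i\|_1\le2\mathrm{Viol}$. This proves (b).

The expected violation of the incentive constraint by $(x_i,u_i)$ on a noisy pair is at most $(H+2)\mathrm{Viol}\le\gamma/M$, so Markov's inequality gives (a). The projections change the revenue term by at most $(H+1)\mathrm{Viol}\le1/M$, which gives (c). ∎

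## 7 Single Buyer: From Local Incentives to a Menu

Fix one buyer and her functions $x,u$ from Theorem 6.1, and write $Q=Q_i(w)$. Let $\mathrm{val}(s)=s\cdot x(s)\le M$ and $p(s)=\mathrm{val}(s)-u(s)$.

Rank the items by their *contributions* $s_jx_j(s)$, largest first, breaking ties by index. Let $\mathrm{low}_r(s)$ be the total contribution of the ranks greater than $r$. Each of these contributions is at most $\mathrm{val}(s)/r$. Let $\Gamma=\lceil c_0L^2/\theta^4\rceil$ for a sufficiently large absolute constant $c_0$.

**Theorem 7.1.** *Let $r\ge1$, $r'=\Gamma r$ and $\gamma\le e^{-r'}$, and write $\mathrm{mid}=\mathrm{low}_r-\mathrm{low}_{r'}$. Given a cost $\Phi$, with $M^{O(r')}$ steps and evaluations of $x,u$ we can compute a menu such that*
$$\frac{\mathrm{Pay}}{1-\varepsilon}-\mathbb E\,\Phi(X)\ \ge\ \mathbb E[p(s)-\Phi(x(s))]-\frac1\varepsilon\,\mathbb E\Big[2\,\mathrm{mid}(s)+9\theta\,\mathrm{val}(s)+\frac7M\Big].$$

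**Proof outline.** Lemma 7.2 bounds $u$ from below using local incentives. Lemma 7.3 bounds the value of an offer from above using concentration. Together they let us price the offers so that a typical type gets about $u(s)$ from her own offer and little more from any other. A discount then keeps her away from less profitable offers.

### 7.1 The offers

In this proof all rounding is to multiples of $M^{-2}$. Let $\hat x(s)$ be $x(s)$ rounded down. Then $\hat x(s)\in Q$ and $s\cdot(x(s)-\hat x(s))\le1/M$.

A type $s$ with $\Phi(x(s))\le M$ receives a *label* $\ell=(J,h,b,\phi)$, where:

- $J$ is the set of items of rank at most $r$, and $h=\hat x_J(s)$;
- $b$ is $u(s)-\big(\mathrm{val}(s)-\mathrm{low}_{r'}(s)\big)-3\theta\,\mathrm{val}(s)-1/M$, rounded down;
- $\phi$ is $\Phi(x(s))$, rounded up.

With $e(s)=\mathrm{mid}(s)+3\theta\,\mathrm{val}(s)+3/M$, the definitions give
$$s_J\cdot h+b\ge u(s)-e(s).\tag{2}$$

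There are $Z_1=M^{O(r)}$ possible labels. Put $\beta=1/(M^2Z_1)$ and $k=\lceil5\theta^{-2}\ln(1/\beta)\rceil=O(rL/\theta^2)$.

A *pattern* is a triple $(\ell,T,y)$, where $T$ is a set of at most $k$ items outside $J$, possibly empty, and $y\in[0,1]^T$ is a grid vector. A type $s$ *has* this pattern if its label is $\ell$ and $\hat x_T(s)=y$. There are $Z_2=M^{O(r+k)}$ patterns. Put $\alpha=1/(M^2Z_2)$ and $\lambda=(5/\theta)\ln(1/\alpha)=O(rL^2/\theta^3)$. The choice of $\Gamma$ ensures that $k+\lambda\le\theta r'$. In particular, $\gamma\le e^{-\lambda}$.

Estimate the probability of every pattern to within $\alpha$, and call a pattern *popular* if its estimate is at least $2\alpha$. Popular patterns have probability at least $\alpha$, and the others at most $3\alpha$. Define
$$K_\ell=\Big\{z\in Q:\ z_J=h,\ \ \Phi(z)\le\phi,\ \ z_T\in\mathrm{conv}\{y:(\ell,T,y)\text{ is popular}\}\text{ for all }T\Big\}.$$
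Here and below, $T$ ranges over the sets of at most $k$ items outside $J$. Discard $\ell$ if its pattern with $T=\emptyset$ is unpopular or if $K_\ell$ is empty. We can separate over $K_\ell$, and hence optimize over it, in time $M^{O(r')}$. For the remaining labels let
$$g_\ell(v)=\max_{z\in K_\ell}\sum_{j\notin J}v_jz_j,\qquad \mathrm{top}_\ell(v)=\max_{z\in K_\ell}\max_T\ v_T\cdot z_T .$$

Using fresh samples, find an empirical quantile $q_\ell\geq0$ with $\Pr[g_\ell\le q_\ell]\ge\beta$ and $\Pr[g_\ell<q_\ell]\le3\beta$. Set $c_\ell=q_\ell-b$, and call $\pi_\ell=c_\ell-\phi$ the *markup* of $\ell$. If $\pi_\ell\ge0$, the menu offers $K_\ell$ at the price
$$(1+3\theta)c_\ell-\varepsilon\pi_\ell\ \ge\ \phi+(1-\varepsilon)\pi_\ell.\tag{3}$$
The null offer has markup zero.

### 7.2 The value of an offer

**Lemma 7.2.** *With probability at least $1-M^{-2}$ over $v$, every remaining label satisfies $u(v)\ge b+v_J\cdot h+\mathrm{top}_\ell(v)$.*

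*Proof.* Fix a popular pattern $(\ell,T,y)$. Let $A$ be the set of types that have it, and let
$$A'=\{v:u(v)<b+v_J\cdot h+v_T\cdot y\}.$$
Suppose that $A'$ has probability at least $\alpha$. Apply Lemma 4.2, where $z(s)$ keeps the contributions of rank greater than $r'$, and $\mathcal E$ is the event in Theorem 6.1(a). For the resulting pair $(s,v)$ we bound the terms of $(v-s)\cdot x(s)$ as follows.

- An item in $J\cup T$ gives at least $v_j\hat x_j(s)-s_jx_j(s)$.
- Any other item of rank at most $r'$ gives at least $-s_jx_j(s)$.
- Each remaining item gives at least $-z_j(s)\,\mathbb I[v_j\ne s_j]$.

Since $|T|\le k$ and $\|z(s)\|_\infty\le\mathrm{val}(s)/r'$,
$$(v-s)\cdot x(s)\ge v_J\cdot h+v_T\cdot y-\big(\mathrm{val}(s)-\mathrm{low}_{r'}(s)\big)-\Big(2\theta+\frac{k+\lambda}{r'}\Big)\mathrm{val}(s).$$
As $(s,v)\notin\mathcal E$, this gives $u(v)\ge b+v_J\cdot h+v_T\cdot y$, which contradicts $v\in A'$.

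So with probability at least $1-\alpha Z_2$, the last inequality holds for all popular patterns at once. It is linear in $y$, and therefore extends to $y=z_T$ for every $z\in K_\ell$. ∎

**Lemma 7.3.** *For every remaining label, $\Pr\big[g_\ell(s)>(1+3\theta)(q_\ell+\mathrm{top}_\ell(s))\big]<\beta$.*

*Proof.* Suppose not. Let $A$ be this event and let $A'=\{g_\ell\le q_\ell\}$. For $s\in A$, take $y\in K_\ell$ attaining $g_\ell(s)$. Let $z(s)$ consist of the numbers $s_jy_j$ for $j\notin J$, with the $k$ largest replaced by zero. Then
$$\|z(s)\|_1\ge g_\ell(s)-\mathrm{top}_\ell(s),\qquad\|z(s)\|_\infty\le\mathrm{top}_\ell(s)/k.$$
Apply Lemma 4.2 with $\beta$ in place of $\alpha$ and $\mathcal E=\emptyset$. The point $y$ is also available to $v$, so by the choice of $k$,
$$q_\ell\ge g_\ell(v)\ge(1-2\theta)\big(g_\ell(s)-\mathrm{top}_\ell(s)\big)-\theta\,\mathrm{top}_\ell(s).$$
Since $1/(1-2\theta)\le1+3\theta$, this contradicts $s\in A$. ∎

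### 7.3 Proof of Theorem 7.1

Call a type $s$ *typical* if three conditions hold: it has no unpopular pattern; it satisfies the conclusion of Lemma 7.2; and $q_\ell\le g_\ell(s)\le(1+3\theta)(q_\ell+\mathrm{top}_\ell(s))$ for every remaining label. A type is atypical with probability at most $8/M^2$.

Let $V_\ell(s)=s_J\cdot h+g_\ell(s)$ be the value of $K_\ell$ to $s$. For a typical type and every remaining label,
$$V_\ell(s)\le(1+3\theta)\big(q_\ell+s_J\cdot h+\mathrm{top}_\ell(s)\big)\le(1+3\theta)(u(s)+c_\ell).\tag{4}$$
Let $\pi(s)\ge0$ be the markup of the offer that $s$ chooses. By (4), the utility of a typical type is at most $(1+3\theta)u(s)+\varepsilon\pi(s)$. This also holds if she chooses the null offer, because $u\ge0$.

Now let $s$ be typical with label $\ell$. We claim that
$$\pi(s)\ge p(s)-\phi-e(s)-\frac{e(s)+3\theta\,\mathrm{val}(s)}\varepsilon.\tag{5}$$
All patterns of $s$ are popular, so $\ell$ remains and $\hat x(s)\in K_\ell$. Thus $V_\ell(s)\ge\mathrm{val}(s)-1/M$, and (4) gives $c_\ell\ge p(s)-e(s)$. If $\pi_\ell<0$, the right side of (5) is therefore negative and the claim holds.

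Otherwise $K_\ell$ is on the menu. By (2),
$$V_\ell(s)\ge s_J\cdot h+q_\ell\ge u(s)+c_\ell-e(s).$$
So this offer gives her utility at least $u(s)-e(s)-3\theta c_\ell+\varepsilon\pi_\ell$. Comparing with the upper bound on her utility,
$$\pi(s)\ge c_\ell-\phi-\frac{e(s)+3\theta(u(s)+c_\ell)}\varepsilon .$$
The right side increases with $c_\ell$ because $3\theta<\varepsilon$. Substituting $c_\ell\ge p(s)-e(s)$ proves (5).

By (3), each type's payment minus $\Phi(X)$ is at least $(1-\varepsilon)\pi(s)$. As $\Phi\ge0$, we get $\mathrm{Pay}/(1-\varepsilon)-\mathbb E\,\Phi(X)\ge\mathbb E\,\pi(s)$.

Unlabeled types have $p(s)-\Phi(x(s))<0$. Atypical types add at most $8/M$ to $\mathbb E[p-\Phi(x)]$. For all other types we use (5) and $\phi\le\Phi(x(s))+1/M$. Adding the errors gives the theorem. ∎

### 7.4 Selling only the low items

To make $\mathrm{mid}$ small, we will need to know that the low contributions can themselves be turned into revenue.

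**Lemma 7.4.** *Given a cost $\Phi$, with $\mathrm{poly}(M)$ steps and evaluations of $x$ we can compute a menu such that*
$$2\,\mathrm{Pay}-\mathbb E\,\Phi(X)\ge\mathbb E[\mathrm{low}_\Gamma(s)-\theta\,\mathrm{val}(s)-\Phi(x(s))]-3/M.$$

*Proof.* The integrand on the right is negative unless $\mathrm{low}_\Gamma(s)\ge\theta\,\mathrm{val}(s)$ and $\Phi(x(s))\le M$. Classify the types that meet both conditions by $(\omega,\phi)$, where $\omega$ is $\mathrm{low}_\Gamma(s)$ rounded down and $\phi$ is $\Phi(x(s))$ rounded up, now to multiples of $1/M$. There are at most $2M^4$ classes.

Define popularity as before with $\alpha=M^{-7}$, and take a popular class that maximizes $\omega-\phi$. The expectation on the right is at most $(\omega-\phi)^++2/M+6/M^2$. If no popular class has $\omega>\phi$, the null menu suffices.

Otherwise, offer $\{z\in Q:\Phi(z)\le\phi\}$ at price $\omega/2$. Suppose that the types who value this offer at most $\omega/2$ have probability at least $\alpha$. Apply Lemma 4.2 to the chosen class and this set, where $z(s)$ keeps the contributions of rank greater than $\Gamma$. Here $\lambda\le35L/\theta$ and $\|z\|_\infty\le\|z\|_1/(\theta\Gamma)$. We obtain a pair with $v\cdot x(s)\ge(1-2\theta-\frac14)\omega>\omega/2$, a contradiction.

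Hence the left side is at least $(1-\alpha)\omega-\phi$, which proves the lemma. ∎

## 8 Many Buyers: From Menus to a Truthful Auction

**Theorem 8.1.** *Fix $H$, caps $w$, $\kappa\in[1,2]$, and laws $\mu$ that we can sample, with $\mathrm{Def}(\mu)\le M^{-6}$. Suppose that for each buyer $i$ there are a number $R_i\ge-M^2$ and a procedure that, given any cost $\Phi$, returns a menu with*
$$\kappa\,\mathrm{Pay}-\mathbb E\,\Phi(X)\ge R_i-\mathbb E_{\mu_i}\Phi.\tag{6}$$
*Then with $\mathrm{poly}(M)$ steps, samples, procedure calls and menu evaluations we can construct a truthful mechanism for $D$ with revenue at least*
$$(1-2\varepsilon)\Big(\frac1\kappa\sum_iR_i+\mathrm{Tail}(w)\Big)-\varepsilon.$$
*The mechanism uses $\mathrm{poly}(M)$ steps and menu evaluations in expectation.*

**Proof outline.** Lemma 8.2 replaces a law by a short list. Lemma 8.3 uses such lists to convert one buyer to a random menu. Lemma 8.4 allocates efficiently with nearly the least shortfall. We then add the tail and remove the shortfall.

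### 8.1 Replacing one buyer

**Lemma 8.2.** *Let $\hat\mu_i$ be the empirical law of $S=\mathrm{poly}(N/\xi)$ samples from $\mu_i$. With high probability, $|\mathrm{Def}(\hat\mu_i,\nu)-\mathrm{Def}(\mu_i,\nu)|\le\xi$ simultaneously for all laws $\nu$ of the other buyers.*

*Proof.* First fix $\nu$. Then
$$\mathrm{Def}(\mu_i,\nu)\le\mathbb E\,\mathrm{Def}(\hat\mu_i,\nu)\le\mathrm{Def}(\mu_i,\nu)+N/\sqrt S.$$
For the first inequality, place $X_i$ at a random position among $S-1$ fresh samples, use the best rule for that list, and apply Jensen's inequality. For the second, apply the best rule for $(\mu_i,\nu)$ to the list. Buyer $i$'s expected shortfall is unchanged, and each interim probability of another buyer moves by at most $1/\sqrt S$ in expectation.

Changing one sample changes the deficit by at most $m/S$, since we may keep the same rule as a function of positions. By McDiarmid's inequality, the two deficits differ by more than $N/\sqrt S+t$ with probability at most $2e^{-2St^2/m^2}$.

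Now take any $\hat\mu_i$ and any $\nu$. Apply the bound just proved to each other buyer in turn, and then round to a grid. This gives laws $\nu'$, each uniform on $S_0=\mathrm{poly}(N/\xi)$ grid points, such that passing from $\nu$ to $\nu'$ changes both $\mathrm{Def}(\mu_i,\cdot)$ and $\mathrm{Def}(\hat\mu_i,\cdot)$ by at most $\xi/3$. The number of possible $\nu'$ is $\exp(\mathrm{poly}(N/\xi))$, independently of $S$. A union bound over them with accuracy $\xi/3$ completes the proof. ∎

Let $\Lambda=M^5$.

**Lemma 8.3.** *Given samplers for any laws $\nu_{-i}$ of the other buyers, we can compute a random menu for buyer $i$ whose law of promises $\nu_i$ under $C_i$ satisfies*
$$\kappa\,\mathrm{Pay}_i-\Lambda\,\mathrm{Def}(\nu_i,\nu_{-i})\ge R_i-\Lambda\,\mathrm{Def}(\mu_i,\nu_{-i})-3n/M^3 .$$

*Proof.* Let $\xi=M^{-8}$. Use Lemma 8.2 to replace the law of each buyer $l\ne i$ by a list $x_{l,1},\dots,x_{l,S}$. Denote these laws by $\hat\nu_{-i}$. For multipliers $\psi=(\psi_{l,\sigma})$, each in $[0,1]^m$, define
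$$\Psi(x,\psi)=\max_{\chi\in[0,1]^m}\Big\{\chi\cdot x+\frac1S\sum_{l,\sigma}\psi_{l,\sigma}\cdot x_{l,\sigma}-\mathbb E_\tau W\big(\chi,(\psi_{l,\tau_l})_{l\ne i}\big)\Big\},$$
where $\tau$ is a uniform vector of positions. By (1), $\mathrm{Def}(\eta,\hat\nu_{-i})=\max_\psi\mathbb E_{x\sim\eta}\Psi(x,\psi)$ for every law $\eta$.

Replace $\mathbb E_\tau$ by an average over $\mathrm{poly}(M)$ sampled vectors. By Hoeffding's inequality and a net, this changes $\Psi$ by at most $\xi$ everywhere. By minimax, $\Psi$ is now the value of a linear program over $\mathrm{poly}(M)$ copies of $P$. It is convex and nondecreasing in $x$. It is concave in $\psi$, with computable supergradients whose entries lie in $[-1,1]$.

Run online projected gradient ascent [Zin03] on $\psi$, keeping the iterates on a fine grid. In round $t$, call the procedure with the cost
$$\Phi^t=\Lambda\big(\Psi(\cdot,\psi^t)-\Psi(0,\psi^t)\big).$$
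This cost is determined by $\psi^t$ and the sampled vectors, so its description has length $\mathrm{poly}(M)$. Let $\eta^t$ be the law of promises of the returned menu. The reward function of round $t$ is $\mathbb E_{\eta^t}\Psi(x,\cdot)$, and we estimate its supergradient by sampling. After $\mathrm{poly}(M)$ rounds the average regret is at most $\xi$.

Output the uniform lottery over these menus, so that $\nu_i$ is the average of the laws $\eta^t$. By the regret bound and then (6),
$$\begin{aligned}\kappa\,\mathrm{Pay}_i-\Lambda\,\mathrm{Def}(\nu_i,\hat\nu_{-i})&\ge\mathrm{avg}_t\big[\kappa\,\mathrm{Pay}^t-\Lambda\,\mathbb E_{\eta^t}\Psi(x,\psi^t)\big]-2\Lambda\xi\\&\ge R_i-\Lambda\,\mathrm{avg}_t\,\mathbb E_{\mu_i}\Psi(x,\psi^t)-2\Lambda\xi\\&\ge R_i-\Lambda\,\mathrm{Def}(\mu_i,\hat\nu_{-i})-3\Lambda\xi .\end{aligned}$$
Returning to $\nu_{-i}$ on both sides costs another $2(n-1)\Lambda\xi$. ∎

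### 8.2 Allocating efficiently

**Lemma 8.4.** *Given samplers for laws $\nu$, there is a randomized allocation rule that uses $\mathrm{poly}(N/\xi)$ steps and samples and has shortfall at most $\mathrm{Def}(\nu)+\xi$.*

*Proof.* On input $X$, draw $S^2$ independent uniform vectors $\tau^t\in[S]^n$ and a uniform index $t^*$. For each buyer $i$, build a list $x_{i,1},\dots,x_{i,S}$ with $X_i$ in position $\tau_i^{t^*}$ and fresh samples elsewhere. Without using $t^*$, find points $a^t\in P$ that minimize
$$\frac1{S^2}\sum_{i,\sigma}\Big\|\Big(\sum_{t:\,\tau^t_i=\sigma}(x_{i,\sigma}-a^t_i)\Big)^+\Big\|_1,$$
and output $a^{t^*}$. When $X\sim\nu$, the index $t^*$ is independent of the lists and the vectors. By Jensen's inequality, the shortfall is at most the expected minimum.

To bound the minimum, let $a$ be the best rule for $\nu$, with interim allocations $y_i$. Take $a^t$ to be its value on the profile indexed by $\tau^t$. The terms $x_{i,\sigma}-y_i(x_{i,\sigma})$ contribute $\mathrm{Def}(\nu)$ in expectation.

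Given the vectors and $x_{i,\sigma}$, the terms $y_{ij}(x_{i,\sigma})-a_{ij}^t$ with $\tau_i^t=\sigma$ have mean zero and lie in $[-1,1]$. Two of them are independent unless their vectors share a position of another buyer. So their sum has second moment at most $S+(n-1)S=nS$. These sums add at most $N\sqrt{n/S}$ in total, which is at most $\xi$ for large $S$. ∎

### 8.3 Proof of Theorem 8.1

**Core.** Apply Lemma 8.3 to buyers $1,\dots,n$ in turn, each time with the current laws of the others. The deficits telescope, and the final laws $\nu$ satisfy
$$\kappa\sum_i\mathrm{Pay}_i-\Lambda\,\mathrm{Def}(\nu)\ge\sum_iR_i-2/M.\tag{7}$$
Since $\sum_i\mathrm{Pay}_i\le M$ and $R_i\ge-M^2$, we get $\mathrm{Def}(\nu)\le1/M$.

**Tail.** To every menu of buyer $i$, add an offer of item $j$ alone, with probability one, at price $(1-w_{ij})t_{ij}-2mH$, whenever this price exceeds $H$. Core types never choose these offers.

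Consider a type with $v_{ij}\ge t_{ij}$ and all other values at most $H$. Every old offer gives her utility at most $w_{ij}v_{ij}+mH$. The new offer for $j$, if present, gives at least $w_{ij}v_{ij}+2mH$, and the other new offers give negative utility. So she pays at least $(1-w_{ij})t_{ij}-3mH$, and this bound is trivial if the offer is absent. The expected total price under $D$ is therefore at least
$$(1-N/H)\Big(\sum_i\mathrm{Pay}_i+\mathrm{Tail}(w)\Big)-3N^2/B.\tag{8}$$

Let $\nu'$ be the laws of the promises under $D$. All promises lie in the sets $P_i$. Allocating nothing whenever some type is outside the core shows that $\mathrm{Def}(\nu')\le1/M+2N^2/H$. Let $\delta=\varepsilon/(10N)$. Lemma 8.4 with $\xi=1/M$ gives a rule $\mathcal A$ for $\nu'$ with shortfall at most $\delta^2$. Let $y_i(x)$ be its interim allocation when buyer $i$ has promise $x$.

**The mechanism.** Draw each buyer's menu, and compute her promise $X_i$ and her price from her report. Then proceed as follows.

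1. By fresh simulations, estimate $y_i(X_i)$ to within $\delta$ in all coordinates, with error probability at most $\delta/n$. *Flag* buyer $i$ if some estimate is more than $2\delta$ below her promise.
2. If some buyer is flagged, give the first such buyer a lottery with marginals $X_i$, and give the others nothing. Otherwise run $\mathcal A$.
3. With probability $\varepsilon$, replace the outcome by one uniformly random buyer-item pair.
4. Let $z_{ij}(x)$ be the probability that buyer $i$ with promise $x$ holds item $j$ after step 3, when the others are truthful. Keep each allocated pair with probability $(1-\varepsilon)X_{ij}/z_{ij}(X_i)$. Charge each buyer $1-\varepsilon$ times her price.

We check that step 4 can be carried out. By Markov's inequality, the expected number of flagged truthful buyers is at most $\delta^2/\delta+\delta=2\delta$. Fix a promise $x$ of buyer $i$, and let $f$ be the probability that it is flagged. After step 2 she holds item $j$ with probability at least
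$$fx_j+(1-f)y_{ij}(x)-2\delta.$$
Either $y_{ij}(x)\ge x_j-3\delta$ or $f\ge1-\delta$, so this is at least $x_j-5\delta$. Step 3 adds at least $\varepsilon/N=10\delta$, and hence $z_{ij}(x)\ge(1-\varepsilon)x_j+5\delta$. Simulating steps 1 to 3 gives a coin of bias $z_{ij}(x)$, so Lemma 4.3 implements step 4 exactly.

The outcome always lies in $\mathcal F$. For every report, a buyer's interim allocation and payment are exactly $1-\varepsilon$ times those of the option selected for that report. The true report selects her best option in every menu, and the null offer is available. So the mechanism is truthful. Its revenue is at least $1-\varepsilon$ times (8), and (7) gives the stated bound. ∎

## 9 Proof of Theorem 1.1

Let $\gamma=\exp(-\Gamma^{1+1/\varepsilon^2})$. Consider the cutoff of Theorem 5.1 and the output of Theorem 6.1, and let $\mu_i$ be the law of $x_i(v_i)$. By Theorem 6.1(b) and Lemma 6.2,
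$$\theta\sum_i\mathbb E\,\mathrm{val}_i\le\theta\big(4L\cdot\mathrm{Rev}+H\,\mathrm{Def}(\mu)\big)\le5\varepsilon^2\mathrm{Rev}.\tag{9}$$

First combine Lemma 7.4 with Theorem 8.1, taking $\kappa=2$ and $R_i=\mathbb E[\mathrm{low}_{i,\Gamma}-\theta\,\mathrm{val}_i]-3/M$. The resulting mechanism cannot earn more than $\mathrm{Rev}$. With (9), this gives
$$\sum_i\mathbb E\,\mathrm{low}_{i,\Gamma}\le3\,\mathrm{Rev}.$$
The rank intervals $(\Gamma^t,\Gamma^{t+1}]$ for $t=1,\dots,1/\varepsilon^2$ are disjoint. So some $r=\Gamma^t$ has $\sum_i\mathbb E\,\mathrm{mid}_i\le3\varepsilon^2\mathrm{Rev}$.

For this $r$, combine Theorem 7.1 with Theorem 8.1, taking $\kappa=1/(1-\varepsilon)$ and
$$R_i=\mathbb E\,p_i-\varepsilon^{-1}\mathbb E[2\,\mathrm{mid}_i+9\theta\,\mathrm{val}_i+7/M]\ge-M^2.$$
By (9) and Theorem 6.1(c), $\sum_iR_i+\mathrm{Tail}(w)\ge(1-56\varepsilon)\mathrm{Rev}$. The resulting mechanism earns at least $(1-60\varepsilon)\mathrm{Rev}$.

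The algorithm tries all $\varepsilon^{-3}$ choices of $(H,r)$. Each yields a truthful mechanism, because parts (a) and (b) of Theorem 6.1 hold for every cutoff. The algorithm estimates the bound (8) for each choice to within $\varepsilon$ by sampling, and outputs the best.

Finally, $L=O(\varepsilon^{-1}\log(N/\varepsilon))$ and $\Gamma=\mathrm{poly}(\varepsilon^{-1}\log N)$. So both $N^{O(\log(1/\gamma)/\theta)}$ and $M^{O(r')}$ are at most $\exp((\varepsilon^{-1}\log N)^{O(1/\varepsilon^2)})$. Rescaling $\varepsilon$ completes the proof. ∎

## 10 Lower Bound for a Subadditive Buyer

A buyer is *subadditive over independent items* if each item carries an independent signal, the value of a set depends only on the signals of its items, and every realized valuation is monotone and subadditive [RW15]. The algorithm may ask value and demand queries about any type. It must output a truthful mechanism with the required revenue with probability at least $2/3$. We count the expected number of queries made in constructing the mechanism and running it once.

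*Proof of Theorem 1.3.* Take items $0,1,\dots,m$ with $m$ even. Only item $0$ has a random signal, which is *low* or *high* with equal probability. Call a set *large* if it contains item $0$ and at least $m/2$ other items. Let $S^*$ be a uniformly random minimal large set.

Both types value every nonempty set that is not large at $2$. The low type values large sets at $3$. The high type values large sets at $4$, except that she values $S^*$ at $3$. These valuations are monotone. They are subadditive because all nonempty sets have values in $[2,4]$. Offering $S^*$ for $3$ and all items for $4$ earns $7/2$.

In any truthful mechanism, suppose that the low type receives a large set with probability $z$, and receives $S^*$ with probability $z^*$. She pays at most $2+z$. The high type gets utility at least $z-z^*$ by imitating her, and so pays at most $4-z+z^*$. The revenue is at most $3+z^*/2$. A $6/7+\varepsilon$ fraction of the optimum therefore requires $z^*\ge7\varepsilon$.

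Thus constructing the mechanism and running it on the low report finds $S^*$ with probability at least $4\varepsilon$. If this takes $q$ queries in expectation, then stopping after $q/\varepsilon$ queries still succeeds with probability at least $3\varepsilon$.

Compare with the valuations that have no exceptional set, using a fixed tie-breaking order for demand queries. A value query is answered differently only if it asks about $S^*$. A demand query is answered differently only if the answer without the exception is $S^*$. So the success probability is at most $(q/\varepsilon+1)/\binom m{m/2}$, which forces $q=2^{\Omega(m)}$. ∎

## References

[BGN17] M. Babaioff, Y. A. Gonczarowski, N. Nisan. The menu-size complexity of revenue approximation. STOC 2017.

[BILW14] M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.

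[BMMP24] K. Bhawalkar, M. Mertzanidis, D. Mohan, A. Psomas. Mechanism design via the interim relaxation. Preprint, 2024.

[CDO+15] X. Chen, I. Diakonikolas, A. Orfanou, D. Paparas, X. Sun, M. Yannakakis. On the complexity of optimal lottery pricing and randomized mechanisms. FOCS 2015.

[CDW12] Y. Cai, C. Daskalakis, S. M. Weinberg. Optimal multi-dimensional mechanism design: Reducing revenue to welfare maximization. FOCS 2012.

[CDW13] Y. Cai, C. Daskalakis, S. M. Weinberg. Understanding incentives: Mechanism design becomes algorithm design. FOCS 2013.

[CDW16] Y. Cai, N. R. Devanur, S. M. Weinberg. A duality based unified approach to Bayesian mechanism design. STOC 2016.

[CH13] Y. Cai, Z. Huang. Simple and nearly optimal multi-item auctions. SODA 2013.

[CHK07] S. Chawla, J. D. Hartline, R. Kleinberg. Algorithmic pricing via virtual valuations. EC 2007.

[CHMS10] S. Chawla, J. D. Hartline, D. L. Malec, B. Sivan. Multi-parameter mechanism design and sequential posted pricing. STOC 2010.

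[COZ22] Y. Cai, A. Oikonomou, M. Zhao. Computing simple mechanisms: Lift-and-round over marginal reduced forms. STOC 2022.

[CW20] N. Collina, S. M. Weinberg. On the (in)-approximability of Bayesian revenue maximization for a combinatorial buyer. EC 2020.

[CZ17] Y. Cai, M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017.

[DDT14] C. Daskalakis, A. Deckelbaum, C. Tzamos. The complexity of optimal mechanism design. SODA 2014.

[DHKN17] S. Dughmi, J. D. Hartline, R. Kleinberg, R. Niazadeh. Bernoulli factories and black-box reductions in mechanism design. STOC 2017.

[DW12] C. Daskalakis, S. M. Weinberg. Symmetries and optimal multi-dimensional mechanism design. EC 2012.

[FFR18] M. Feldman, O. Friedler, A. Rubinstein. 99% revenue via enhanced competition. EC 2018.

[GLS88] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.

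[HKM11] J. D. Hartline, R. Kleinberg, A. Malekian. Bayesian incentive compatibility via matchings. SODA 2011.

[Hub16] M. Huber. Nearly optimal Bernoulli factories for linear functions. *Combinatorics, Probability and Computing*, 2016.

[JL26] Y. Jin, P. Lu. Benchmark-tight approximation ratio of simple mechanism for a unit-demand buyer. arXiv:2606.10169.

[KMS+19] P. K. Kothari, D. Mohan, A. Schvartzman, S. Singla, S. M. Weinberg. Approximation schemes for a unit-demand buyer with independent items via symmetries. FOCS 2019.

[KOS04] A. Klivans, R. O'Donnell, R. Servedio. Learning intersections and thresholds of halfspaces. *Journal of Computer and System Sciences*, 2004.

[LLW26] B. Liu, Z. Liu, Z. Wang. Optimal multi-item auctions with i.i.d. values. arXiv:2610.11051.

[LY13] X. Li, A. C.-C. Yao. On revenue maximization for selling multiple independently distributed items. *PNAS*, 2013.

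[MOS13] E. Mossel, K. Oleszkiewicz, A. Sen. On reverse hypercontractivity. *Geometric and Functional Analysis*, 2013.

[RW15] A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. EC 2015.

[Zin03] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
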